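\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\vol}{vol}
\numberwithin{equation}{section}

\newtheorem*{sthm}{Slope Theorem}
\newtheorem*{vthm}{Volume Theorem}
\newtheorem*{pthm}{Pencil Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\begin{document}
\title[The effective cone of symmetric products]{Asymptotic shape of the effective cone\\ for symmetric products of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine asymptotically the cone of effective divisors on the $d$-th symmetric product of a very general curve of genus $g$. We show that its unknown boundary ray is spanned by $\theta-\mu x$, where $\mu=(\sqrt g-\sqrt d)^2+O(g^{3/5})$ uniformly for $2\le d\le g$. The lower bound holds on every curve. The upper bound comes from moving points into the fibres of a pencil. With error $o(g)$, it holds on every simply branched cover of the line whose degree is large but $o(g)$, and so on all smooth plane curves.
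\end{abstract}

\maketitle
\begin{footnotesize}
\tableofcontents
\end{footnotesize}

\section*{Introduction}
Special linear series on a curve can be studied through the cycles they define on its symmetric products. Macdonald \cite{macd} computed the intersection numbers of these cycles, and Ran \cite{ran} laid the foundations for the same calculus in families of nodal curves. In both settings the basic divisor classes are the norms of line bundles on the curve and the discriminant. Behind the enumerative questions lies an existence question: which combinations of these classes are effective? This is open even for a single general curve. Here we answer it asymptotically, for all ratios of the number of points to the genus.

Let $C$ be a smooth projective curve of genus $g\geq 2$, and let $C^{(d)}$, $d\ge 2$, be its symmetric product. Write $x$ for the class of $p+C^{(d-1)}$ and $\theta$ for the pullback of the theta divisor. Half the class of the discriminant is
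\[\Gamma=(g+d-1)x-\theta .\]
The \emph{effective slope} of $C^{(d)}$ is
\[\mu_d(C)=\max\{\mu:\ \theta-\mu x \text{ is pseudoeffective}\}.\]
For very general $C$, the classes $x,\theta$ span the N\'eron--Severi space, and Kouvidakis \cite{kou} showed that $\Gamma$ spans one boundary ray of the pseudoeffective cone. So the cone is determined by the single number $\mu_d(C)$.

One has $\mu_d=0$ for $d>g$ and $\mu_g=1$. For a general curve, Mustopa computed $\mu_{g-1}$ and $\mu_{g-2}$ in \cite{mus1,mus2}. At the other end, Kouvidakis conjectured that $\mu_2=g-\sqrt g$ on a very general curve. For $g\ge 10$ this follows, by \cite{ck,ross}, from Nagata's conjecture, which was recently proved in \cite{oai}. In between, the classical estimates are
\[\lfloor g/d\rfloor\le \mu_d(C)\le g-d+1 .\]
The first comes from Brill--Noether theory and the second from intersecting with $\theta^{d-1}$. See \cite[Remark 2.12]{bklv} for a survey of refinements, and \cite{pac,fm} for the nef cone. When $d/g$ tends to a number in $(0,1)$, the left side is bounded and the right side is linear in $g$. As far as we know, even the order of growth of $\mu_d$ has not appeared in the literature. Our main result is the following.

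\begin{sthm}
Let $C$ be a general curve of genus $g$ and let $2\le d\le g$. Then
\[(\sqrt g-\sqrt d)^2\ <\ \mu_d(C)\ \le\ (\sqrt g-\sqrt d)^2+30\,g^{1/2}d^{1/10}.\]
In particular, if $g\to\infty$ and $d/g\to\alpha\in[0,1]$, then $\mu_d(C)/g\to(1-\sqrt\alpha)^2$.
\end{sthm}

In terms of the discriminant, the least $N$ for which $Nx-\Gamma$ is pseudoeffective is
\[N=2\sqrt{gd}\,\bigl(1+O(d^{-2/5})\bigr).\]
To see what this means, recall that a $g^{d-1}_N$ on $C$ gives an effective divisor of class $Nx-\Gamma$. On a plane curve of large degree $n$, the curves of large degree $u<n$ cut out such a series with $d\approx u^2/2$ and $N=nu\approx 2\sqrt{gd}$. A general curve has no $g^{d-1}_N$ until $N\geq g+d-1-g/d$. Nevertheless, after passing to multiples, its symmetric products carry divisors which are asymptotically as good as those of a plane curve, and no better.

Each of the two inequalities is a case of a more general statement. Let $\lambda_{g,d}$ be the smallest zero of the Laguerre polynomial $L_d^{(g-d)}$.

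\begin{vthm}
Let $C$ be any curve of genus $g$ and let $2\le d\le g$. For $0\le\mu<\lambda_{g,d}$ we have
\[\vol(\theta-\mu x)\ \ge\ (\theta-\mu x)^d\ >\ 0 .\]
Consequently $\mu_d(C)\ge\lambda_{g,d}>(\sqrt g-\sqrt d)^2$.
\end{vthm}

\begin{pthm}
Suppose $C$ has a map to $\PP^1$ of degree $k\ge2$ with doubly transitive monodromy, for instance a simply branched one. Put $\hat g=gk/(k-1)$. Then for all $d\geq 2$,
\[\mu_d(C)\ \le\ (\sqrt{\hat g}-\sqrt d)^2+12\,(\hat g d)^{1/6}k^{2/3}.\]
\end{pthm}

Thus the asymptotic formula also holds on many explicit curves, including all smooth plane curves (Corollary \ref{explicit}). The Slope Theorem is obtained by specializing to a curve with a pencil of degree about $g^{1/2}d^{-1/10}$.

The Volume Theorem is proved in \S\ref{volume-sec}. The classes in question need not be nef, so their volumes are not a priori given by Macdonald's formula. We show that the volumes satisfy the three-term recurrence of that formula as an inequality. We then compare ratios of consecutive terms, as in Shearer's proof \cite{shearer} of the sharp Lov\'asz local lemma.

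The Pencil Theorem is the main point. Its proof, in \S\S\ref{sheets-sec}--\ref{optim-sec}, has four steps.

(i) We pass to the Galois closure $B$ of the pencil, over which the fibre splits into $k$ sheets.

(ii) Starting with an effective divisor, we move the $d$ points into the fibre one at a time. Each point goes to a sheet along which the divisor has vanished to the least order so far, and we take the leading term there.

(iii) These orders of vanishing form a nondecreasing sequence. If it grows quickly, the divisor loses degree along $B$ to the points not yet moved. If it grows slowly, the divisor loses degree at the branch points. Since the degree stays nonnegative, we get one inequality at each step.

(iv) The two losses are roughly reciprocal, and balancing them gives $2\sqrt{\hat gd}$.

Taking successive leading terms is the construction underlying Newton--Okounkov bodies \cite{lm}, except that our flag is chosen in response to the divisor. The sums in Lemma \ref{overlap} were suggested by the similar ones in Cavey's description \cite{cavey} of Newton--Okounkov bodies of Hilbert schemes of toric surfaces. Neither these results nor Nagata's conjecture are used in the proofs.

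\medskip\noindent
\textbf{Convention.} The ground field is $\C$. Curves are smooth, connected and projective. A \emph{general} curve is one in a suitable dense Zariski open subset of moduli. Numerical equivalence is written $\equiv$, and $t_+=\max(t,0)$.

\part{Existence of divisors}

\section{Review of divisor classes}\label{review-sec}
References for this section are \cite{macd}, \cite[Ch.~VII, VIII]{acgh} and \cite{pag}.

\subsection{The Cartesian product}
On $C^r$, let $x_i$ be the class of a fibre of the $i$-th projection and let $\Delta_{ij}$ be the diagonals. Put $\delta_{ij}=\Delta_{ij}-x_i-x_j$. This is the K\"unneth component of $\Delta_{ij}$ in $H^1\otimes H^1$. Under the finite map $C^r\to C^{(r)}$, the classes $x$, $\Gamma$, $\theta$ pull back to
\[\sum_i x_i,\qquad \sum_{i<j}\Delta_{ij},\qquad \theta_r:=g\sum_i x_i-\sum_{i<j}\delta_{ij}.\]
A class is big, or pseudoeffective, if and only if its pullback is, and volumes are multiplied by $r!$. Since $x$ is ample, $\theta-\mu x$ is big on $C^{(d)}$ exactly when $\mu<\mu_d(C)$. Note that
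\begin{equation}\label{N-mu}
\theta-\mu x=Nx-\Gamma,\qquad N=g+d-1-\mu .
\end{equation}

On $C^r\times C$, put $\Xi=\sum_{i\le r}\delta_{i,r+1}\in H^1(C^r)\otimes H^1(C)$. In cohomology we have $\delta_{i,r+1}^2=-2g\,x_ix_{r+1}$ and $\delta_{i,r+1}\delta_{j,r+1}=\delta_{ij}x_{r+1}$ for $i\ne j$. Hence
\begin{equation}\label{Xi}
\theta_{r+1}=\theta_r+gx_{r+1}-\Xi,\qquad \Xi^2=-2\,\theta_r\,x_{r+1}.
\end{equation}

\subsection{Self-intersections}
For $r\le g$ we have $\theta^jx^{r-j}=g!/(g-j)!$ on $C^{(r)}$. Therefore
\[P_r(\mu):=(\theta-\mu x)^r=\sum_j\binom rj\frac{g!}{(g-j)!}(-\mu)^{r-j}=r!\,L_r^{(g-r)}(\mu).\]
This is $r!$ times the coefficient of $z^r$ in $\Phi=e^{-\mu z}(1+z)^g$. From $\partial_\mu\Phi=-z\Phi$ and $(1+z)\partial_z\Phi=(g-\mu-\mu z)\Phi$ we get $P_r'=-rP_{r-1}$ and
\begin{equation}\label{recurrence}
P_{r+1}=(g-\mu-r)P_r-\mu rP_{r-1},\qquad P_0=1,\quad P_1=g-\mu .
\end{equation}

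\begin{lem}\label{laguerre}
Let $2\le d\le g$. If $0\le\mu<\lambda_{g,d}$, then $P_r(\mu)>0$ for all $r\le d$. Moreover $\lambda_{g,d}>(\sqrt g-\sqrt d)^2$.
\end{lem}
\begin{proof}
The zeros of the Laguerre polynomial $P_d$ are real and positive. The $P_r$ with $r<d$ are proportional to its derivatives, so by Rolle's theorem they have no zeros below $\lambda_{g,d}$. As $P_r(0)>0$, the first assertion follows.

Now let $0<\mu\le(\sqrt g-\sqrt d)^2$, so that $g-\mu-d\ge2\sqrt{\mu d}$. We have $P_1/P_0\ge\sqrt{\mu d}$. If $r<d$ and $P_r/P_{r-1}\ge\sqrt{\mu d}$, then \eqref{recurrence} gives
\[P_{r+1}/P_r\ge g-\mu-d-\sqrt{\mu d}\ge\sqrt{\mu d}.\]
Thus $P_d$ is positive on the closed interval $[0,(\sqrt g-\sqrt d)^2]$.
\end{proof}

\subsection{Two facts about positivity}\label{facts}
We use the following published results.

(a) Let $L$ be a big $\Q$-divisor on a smooth projective $r$-fold $X$. Then there is a sequence of birational morphisms $\nu:Y\to X$, with $Y$ smooth and projective, and of decompositions $\nu^*L\equiv A+E$ into an ample and an effective $\Q$-divisor, such that
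\[A^r\to\vol(L),\qquad A^{r-1}E\to0 .\]
This is Fujita approximation together with the orthogonality estimate of \cite{bdpp}; see \cite[Theorems 11.4.4 and 11.4.21]{pag}.

(b) Given a line bundle on a smooth projective family of varieties, the set of fibres on which it is not pseudoeffective is Zariski open. Indeed, by \cite[Theorems 9.1 and 8.1]{totaro}, a line bundle on an $r$-fold fails to be pseudoeffective exactly when its dual is $(r-1)$-ample, and $q$-ampleness is open in families.

\section{Proof of the Volume Theorem}\label{volume-sec}

\subsection{Adding a point}
Fix a rational number $\mu$ with $0\le\mu<g$. On $C^r$ set
\[L_r=\theta_r-\mu\sum_ix_i,\qquad v_r=\vol(L_r)/r!,\]
so that $v_r$ is the volume of $\theta-\mu x$ on $C^{(r)}$. We have $v_1=g-\mu$, and we put $v_0=1$.

\begin{prop}\label{three-term}
If $r\ge1$ and $v_r>0$, then
\[v_{r+1}\ \ge\ (g-\mu-r)v_r-\mu r\,v_{r-1}.\]
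\end{prop}
\begin{proof}
Take $\nu:Y\to C^r$ and $\nu^*L_r\equiv A+E$ as in \S\ref{facts}(a). We omit pullbacks from the notation. On $Y\times C$ consider
\[M=A+(g-\mu)x_{r+1}-\Xi .\]
By \eqref{Xi} we have $L_{r+1}\equiv M+E$, so $\vol(L_{r+1})\ge\vol(M)$.

On each fibre of $Y\times C\to C$, the class $M$ is numerically equivalent to $A$. Hence $M$ is relatively ample. For $m$ large and divisible, the higher direct images of $\OO(mM)$ on $C$ vanish, so $H^i(\OO(mM))=0$ for $i\ge2$. Thus $h^0(\OO(mM))\ge\chi(\OO(mM))$, and therefore $\vol(M)\ge M^{r+1}$.

In expanding $M^{r+1}$, only the terms of K\"unneth degree $2$ along the last factor contribute. By \eqref{Xi} and the relation $\theta_r\equiv A+E+\mu\sum x_i$,
\begin{align*}
\frac{M^{r+1}}{r+1}&=(g-\mu)A^r-rA^{r-1}\theta_r\\
&=(g-\mu-r)A^r-rA^{r-1}E-\mu r\sum_{i=1}^rA^{r-1}x_i ,
\end{align*}
where the products on the right are taken on $Y$.

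We claim that $A^{r-1}x_i\le(r-1)!\,v_{r-1}$. For $r=1$ both sides equal $1$. For $r\ge2$, let $Y_p$ be a general fibre of the $i$-th projection $Y\to C$. It is smooth and irreducible, maps birationally to $C^{r-1}$, and is not contained in the support of $E$. The class $L_r$ restricts to $L_{r-1}$ on $C^{r-1}$, so $L_{r-1}\equiv A|_{Y_p}+E|_{Y_p}$. Hence
\[A^{r-1}x_i=\vol(A|_{Y_p})\le\vol(L_{r-1}),\]
as claimed. Passing to the limit in \S\ref{facts}(a), we obtain
\[r!\,v_{r+1}\ \ge\ (g-\mu-r)\,r!\,v_r-\mu r\cdot r!\,v_{r-1}.\qedhere\]
\end{proof}

\subsection{Conclusion of proof}
Let $0\le\mu<\lambda_{g,d}$ be rational. By Lemma \ref{laguerre}, the numbers $P_r=P_r(\mu)$ are positive for $r\le d$; in particular $\mu<g$. We show by induction that, for $1\le r\le d$,
\[v_r>0\qquad\text{and}\qquad v_r/v_{r-1}\ge P_r/P_{r-1}.\]
This is clear for $r=1$. If it holds for some $r<d$, then Proposition \ref{three-term} and \eqref{recurrence} give
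\[\frac{v_{r+1}}{v_r}\ \ge\ g-\mu-r-\mu r\frac{v_{r-1}}{v_r}\ \ge\ g-\mu-r-\mu r\frac{P_{r-1}}{P_r}\ =\ \frac{P_{r+1}}{P_r}\ >\ 0 .\]
Multiplying the ratios, we get $v_d\ge P_d>0$. The inequality extends to real $\mu$ by continuity of the volume. Together with Lemma \ref{laguerre}, this proves the Volume Theorem.\qed

\part{Pencils}

\section{Pencil Theorem: set-up}\label{sheets-sec}
Fix a map $f:C\to\PP^1$ of degree $k\geq 2$ with doubly transitive monodromy group $G$, and put
\[\gamma=\frac g{k-1},\qquad\text{so that}\qquad \hat g=k\gamma=g+\gamma .\]

\subsection{Sheets}
Let $B\to\PP^1$ be the Galois closure of $f$. There are exactly $k$ morphisms $\phi_1,\dots,\phi_k:B\to C$ over $\PP^1$. Each has degree $e=|G|/k$, and $G$ permutes them doubly transitively. We call their graphs
\[\Sigma_1,\dots,\Sigma_k\subset B\times C\]
the \emph{sheets}.

\begin{lem}\label{sheet-lem}
For real numbers $\alpha_1,\dots,\alpha_k$ and any index $a$,
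\[\Sigma_a\cdot\sum_b\alpha_b\Sigma_b=2e\Bigl(\sum_b\alpha_b+\gamma\sum_b(\alpha_b-\alpha_a)\Bigr).\]
\end{lem}
\begin{proof}
The normal bundle of $\Sigma_a$ is $\phi_a^*T_C$, so
\[\Sigma_a^2=e(2-2g)=2e(1+\gamma-k\gamma).\]
The divisor $\sum_b\Sigma_b$ is the pullback of the diagonal of $\PP^1\times\PP^1$. Indeed, the two agree over the generic point of $B$, and neither contains a fibre of $B\times C\to B$. Hence $\Sigma_a\cdot\sum_b\Sigma_b=2|G|=2ke$. By double transitivity, $\Sigma_a\cdot\Sigma_b$ is the same for all $b\ne a$. So it equals
\[\frac{2ke-e(2-2g)}{k-1}=2e(1+\gamma).\]
The formula follows.
\end{proof}

\subsection{The ambient spaces}\label{ambient}
Fix $d\ge2$. For $0\le j\le d-1$ put
\[X_j=B\times C^{d-j}.\]
On $X_j$, let $F$ be the class of a fibre over $B$, and let $\Delta=\sum_{i<l}\Delta_{il}$. Let $\Sigma_{a,i}$ be the pullback of $\Sigma_a$ by the projection to $B$ and the $i$-th copy of $C$. The $\Sigma_{a,i}$ and the $\Delta_{il}$ are pairwise distinct prime divisors. A divisor on $X_j$ is called \emph{symmetric} if it is invariant under permutations of the copies of $C$.

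For $1\le j\le d-1$, placing the last point on the sheet $\Sigma_a$ defines an embedding
\[\iota_a:X_j\to X_{j-1},\qquad (t,z)\mapsto(t,z,\phi_a(t)).\]
Its image is $\Sigma_{a,r}$, where $r=d-j+1$. The pullback $\iota_a^*$ takes $F$, $x_i$ and $\Sigma_{b,i}$, for $i<r$, to the classes with the same names. Furthermore
\begin{equation}\label{pullbacks}
\iota_a^*x_r\equiv eF,\qquad \iota_a^*\Sigma_{b,r}\equiv(\Sigma_a\cdot\Sigma_b)F,\qquad \iota_a^*\Delta=\Delta+\sum_{i<r}\Sigma_{a,i}.
\end{equation}
The last formula is an equality of divisors.

\section{Filling a fibre}\label{fill-sec}
Throughout this section, $N$ is a rational number such that $Nx-\Gamma$ is big on $C^{(d)}$.

\subsection{The construction}
Choose an effective $\Q$-divisor of class $Nx-\Gamma$, pull it back to $X_0$, and add $\Delta$. The result is a symmetric $\Q$-divisor
\[Z_0\ge\Delta,\qquad Z_0\equiv N\sum_ix_i .\]
In particular $N>0$. Being pulled back from $C^d$, the divisor $Z_0$ has no component $\Sigma_{a,i}$.

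We construct inductively, for $0\le j\le d-1$, a symmetric $\Q$-divisor $Z_j\ge\Delta$ on $X_j$ with no component $\Sigma_{a,i}$, together with rational numbers $y_j$ and $\alpha^j_1,\dots,\alpha^j_k$, such that
\begin{equation}\label{class}
Z_j\equiv e\,y_jF+\sum_{i=1}^{d-j}\Bigl(Nx_i-\sum_b\alpha^j_b\,\Sigma_{b,i}\Bigr).
\end{equation}
We start with $y_0=0$ and $\alpha^0_b=0$, and we write $h_j=\sum_b\alpha^j_b$.

Suppose $Z_{j-1}$ has been constructed, where $1\le j\le d-1$. Put
\[p_j=\min_b\alpha^{j-1}_b ,\]
and let $a_j$ be an index at which the minimum is attained. The effective divisor $Z_{j-1}-\Delta$ does not contain the image of $\iota_{a_j}$. So, by \eqref{pullbacks}, $\iota_{a_j}^*Z_{j-1}$ is a well-defined symmetric $\Q$-divisor with
\[\iota_{a_j}^*Z_{j-1}\ \ge\ \Delta+\sum_i\Sigma_{a_j,i}.\]
By symmetry, its coefficient $m_b$ along $\Sigma_{b,i}$ is independent of $i$. Define
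\[Z_j=\iota_{a_j}^*Z_{j-1}-\sum_{b,i}m_b\Sigma_{b,i},\qquad \alpha^j_b=\alpha^{j-1}_b+m_b .\]
Then $Z_j$ is symmetric, $Z_j\ge\Delta$, and $Z_j$ has no component $\Sigma_{b,i}$. Since $m_b\ge0$ and $m_{a_j}\ge1$,
\begin{equation}\label{growth}
\alpha^j_b\ge\alpha^{j-1}_b\ \text{ for all }b,\qquad\alpha^j_{a_j}\ge p_j+1 .
\end{equation}
Finally, \eqref{pullbacks} and Lemma \ref{sheet-lem} show that \eqref{class} holds with
\begin{equation}\label{y-step}
y_j=y_{j-1}+N-2h_{j-1}-2\gamma\sum_b(\alpha^{j-1}_b-p_j).
\end{equation}
This completes the construction. We record that
\begin{equation}\label{p-h}
0=p_1\le p_2\le\cdots\le p_{d-1},\qquad h_j\ge h_{j-1}\ge kp_j .
\end{equation}

\subsection{The branching term}
The last term in \eqref{y-step} comes from the points where different sheets meet. The next lemma shows that it is large unless the $p_j$ grow quickly.

\begin{lem}\label{overlap}
For $1\le j\le d-1$,
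\[2\sum_{l=1}^j\sum_b(\alpha^{l-1}_b-p_l)\ \ge\ \frac{j^2}{p_j+1}-j .\]
\end{lem}
\begin{proof}
Fix $l$, and consider the indices $i<l$ with $p_i+1>p_l$. Their sheets $a_i$ are distinct. For if $i<i'<l$ and $a_i=a_{i'}$, then \eqref{growth} gives
\[p_l\ge p_{i'}=\alpha^{i'-1}_{a_i}\ge p_i+1 .\]
Again by \eqref{growth}, $\alpha^{l-1}_{a_i}\ge p_i+1$ for all $i<l$. Since every term $\alpha^{l-1}_b-p_l$ is nonnegative, it follows that
\[\sum_b(\alpha^{l-1}_b-p_l)\ \ge\ \sum_{i<l}(p_i+1-p_l)_+ .\]

Now $(p_i+1-p_l)_+$ is the length of $[p_i,p_i+1]\cap[p_l,p_l+1]$. Let $\rho$ be the sum of the characteristic functions of the intervals $[p_i,p_i+1]$, $1\le i\le j$. It is supported in $[0,p_j+1]$ and has integral $j$. By the Cauchy--Schwarz inequality,
\[j+2\sum_{i<l\le j}(p_i+1-p_l)_+=\int\rho^2\ \ge\ \frac{j^2}{p_j+1}.\qedhere\]
\end{proof}

\subsection{The basic inequality}
\begin{prop}\label{basic}
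The positive numbers $q_j=k(p_j+1)$ satisfy, for $1\le j\le d-1$,
\begin{equation}\label{basic-eq}
N+\gamma\ \ge\ \frac2j\sum_{i\le j}q_i+\frac{d-j}j\,q_j+\frac{\hat g\,j}{q_j}-\frac{2dk}j .
\end{equation}
\end{prop}
\begin{proof}
For general $z\in C^{d-j}$, the curve $B\times\{z\}$ is not contained in the support of $Z_j$, so it meets $Z_j$ nonnegatively. Its intersection numbers with $F$, $x_i$, $\Sigma_{b,i}$ are $1$, $0$, $e$ respectively. Therefore \eqref{class} gives
\[y_j\ge(d-j)h_j .\]
Summing \eqref{y-step}, and then using \eqref{p-h} and Lemma \ref{overlap}, we obtain
\begin{align*}
jN&\ge2\sum_{l\le j}h_{l-1}+(d-j)h_j+2\gamma\sum_{l\le j}\sum_b(\alpha^{l-1}_b-p_l)\\
&\ge2k\sum_{l\le j}p_l+(d-j)kp_j+\gamma\Bigl(\frac{j^2}{p_j+1}-j\Bigr)\\
&=2\sum_{l\le j}q_l+(d-j)q_j-(d+j)k+\frac{\hat g\,j^2}{q_j}-\gamma j .
\end{align*}
Now divide by $j$ and use $d+j\le2d$.
\end{proof}

\section{Optimization and proof of the Pencil Theorem}\label{optim-sec}

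\subsection{A numerical lemma}
Put $S=\sqrt{\hat gd}$. For $j$ small compared with $d$, the main part of the right side of \eqref{basic-eq} is $dq_j/j+\hat gj/q_j$, which is at least $2S$. This already gives the leading term of the Pencil Theorem. To get the stated error term, we use \eqref{basic-eq} for a whole range of $j$.

\begin{lem}\label{numerical}
Suppose that positive numbers $q_j$ satisfy \eqref{basic-eq} for $1\le j\le J$, where $J$ is an integer with $1\le J\le d/2$. Then
\[N+\gamma\ \ge\ 2S-\frac{11}2\,S\,\Bigl(\frac Jd\Bigr)^2-\frac{4dk}J .\]
\end{lem}
\begin{proof}
Put
\[\epsilon=2-\frac{N+\gamma}S,\qquad\kappa=\frac{2dk}S,\qquad\xi=\frac Jd .\]
We must show that $\epsilon\le\frac{11}2\xi^2+2\kappa/J$, and we may assume $\epsilon>0$.

Write $q_j=(Sj/d)(1+w_j)$, where $w_j>-1$. After division by $S$, the right side of \eqref{basic-eq} becomes
\[\frac1d+\frac2{dj}\sum_{i\le j}iw_i-\frac jd\,w_j+(1+w_j)+\frac1{1+w_j}-\frac\kappa j .\]
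Dropping the term $1/d$, we find for $j\le J$ that
\begin{equation}\label{w-eq}
\epsilon+\frac{w_j^2}{1+w_j}-\frac jd\,w_j\ \le\ \frac\kappa j-\frac2{dj}\sum_{i\le j}iw_i .
\end{equation}
Let $W\ge0$ be the least nonnegative number such that $-w_i\le W\sqrt{J/i}$ for all $i\le J$. Then for $j\le J$,
\begin{equation}\label{W-eq}
-\frac2{dj}\sum_{i\le j}iw_i\ \le\ \frac{2W\sqrt{Jj}}d\ \le\ 2\xi W .
\end{equation}

If $W>0$, there is an index $j\le J$ with $w_j=-W\sqrt{J/j}<0$. For this $j$ the left side of \eqref{w-eq} is at least $w_j^2=W^2J/j$. Multiplying by $j/J\le1$ gives $W^2\le\kappa/J+2\xi W$. So in all cases $W\le2\xi+\sqrt{\kappa/J}$, and hence
\[2\xi W\ \le\ 4\xi^2+2\xi\sqrt{\kappa/J}\ \le\ 5\xi^2+\kappa/J .\]

Next, since $\xi\le\frac12$, we have
\[\frac{w^2}{1+w}-\xi w\ \ge\ -\frac{\xi^2}2\qquad\text{for all }w>-1 .\]
Indeed, the left side is nonnegative for $w\le0$ and for $w\ge1$, and it is at least $w^2/2-\xi w$ in between. Now \eqref{w-eq} and \eqref{W-eq} for $j=J$ give
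\[\epsilon\ \le\ \frac{\xi^2}2+\frac\kappa J+5\xi^2+\frac\kappa J .\qedhere\]
\end{proof}

\subsection{Conclusion of proof}
Let $\mu<\mu_d(C)$ be rational and let $N=g+d-1-\mu$. By \eqref{N-mu}, $Nx-\Gamma$ is big, so \S\ref{fill-sec} applies. Put $\tau=(k/S)^{1/3}$, so that
\[S\tau^2=k/\tau=(\hat gd)^{1/6}k^{2/3},\qquad \tau^3d=S/\gamma .\]
We claim that
\begin{equation}\label{final}
N+\gamma\ \ge\ 2S-12\,S\tau^2 .
\end{equation}
As $N>0$, this is clear if $\tau^2\ge1/6$ or if $\gamma\ge2S$. Otherwise $\tau<1/2$ and $\tau d>1/(2\tau^2)>3$. The integer $J=\lfloor\tau d\rfloor$ then satisfies
\[\tfrac34\,\tau d\le J\le\tau d\le d/2 .\]
Proposition \ref{basic} and Lemma \ref{numerical} give
\[N+\gamma\ \ge\ 2S-\Bigl(\frac{11}2+\frac{16}3\Bigr)S\tau^2,\]
which proves \eqref{final}. Since $g+\gamma=\hat g$, we conclude that
\[\mu\ \le\ \hat g+d-2S+12\,S\tau^2=(\sqrt{\hat g}-\sqrt d)^2+12\,(\hat gd)^{1/6}k^{2/3}.\]
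Letting $\mu$ tend to $\mu_d(C)$ proves the Pencil Theorem.\qed

\section{The general curve}\label{general-sec}

\subsection{Proof of the Slope Theorem}
\begin{lem}\label{open}
If $\mu_d(C_0)<c$ for one curve $C_0$ of genus $g$, then $\mu_d(C)<c$ for a general curve $C$ of genus $g$.
\end{lem}
\begin{proof}
Choose a rational $\mu$ with $\mu_d(C_0)<\mu<c$, and let $N=g+d-1-\mu$. Let $\mathcal C\to U$ be a family of curves over an irreducible variety which maps onto the moduli space. On the $d$-fold fibre product $\mathcal C^d_U$ consider the $\Q$-line bundle
\[\frac N{2g-2}\sum_i\mathrm{pr}_i^*\,\omega_{\mathcal C/U}-\sum_{i<j}\Delta_{ij}.\]
On each fibre it is numerically the pullback of $\theta-\mu x$. It is not pseudoeffective on $C_0^d$. By \S\ref{facts}(b), the same is true over a dense open subset of $U$.
\end{proof}

The lower bound in the Slope Theorem is part of the Volume Theorem. For the upper bound, note that $g\le\hat g=g+\gamma\le2g$. So in the situation of the Pencil Theorem,
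\begin{equation}\label{simple}
\mu_d(C)\ \le\ (\sqrt g-\sqrt d)^2+\frac g{k-1}+12\,(2gd)^{1/6}k^{2/3}.
\end{equation}
By the Riemann existence theorem, for every $k\ge2$ there is a curve $C_0$ of genus $g$ with a simply branched map of degree $k$ to $\PP^1$. The monodromy group of such a map is transitive and generated by transpositions, so it is the full symmetric group.

Put $u=g^{1/2}d^{-1/10}$, which is at least $1$ since $d\le g$. Take $k=1+\lceil u\rceil$, so that $k-1\ge u$ and $k\le3u$. Then \eqref{simple} gives
\[\mu_d(C_0)-(\sqrt g-\sqrt d)^2\ \le\ \bigl(1+12\cdot2^{1/6}\,3^{2/3}\bigr)\,g^{1/2}d^{1/10}\ <\ 30\,g^{1/2}d^{1/10}.\]
Lemma \ref{open} completes the proof.\qed

\subsection{Complements and consequences}
The formula does not require general moduli.

\begin{cor}\label{explicit}
Consider a sequence of curves $C$ of genus $g$, each with a pencil of degree $k$ with doubly transitive monodromy. If $k\to\infty$ and $k/g\to0$, then
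\[\mu_d(C)=(\sqrt g-\sqrt d)^2+o(g)\]
uniformly for $2\le d\le g$. For smooth plane curves the error is $O(g^{2/3})$.
\end{cor}
\begin{proof}
Combine the Volume Theorem with \eqref{simple}. For a smooth plane curve of degree $n$, projection from a general point of the plane is simply branched of degree $k=n$, and $g=\binom{n-1}2$.
\end{proof}

When $d$ is close to $g$, a different choice of $k$ does better.

\begin{cor}
For a general curve of genus $g$ and $2\le d\le g$,
\[0<\sqrt{\mu_d(C)}-(\sqrt g-\sqrt d)<6\,g^{1/4}.\]
In particular, $\mu_d(C)/(\sqrt g-\sqrt d)^2\to1$ whenever $(g-d)/g^{3/4}\to\infty$.
\end{cor}
\begin{proof}
Take $k=1+\lceil g^{1/4}\rceil$. Then $\sqrt{\hat g}-\sqrt g\le\frac12g^{1/4}$ and $12(\hat gd)^{1/6}k^{2/3}\le29\,g^{1/2}$. Since $\frac12+\sqrt{29}<6$, the result follows from the Pencil Theorem, Lemma \ref{open} and the Volume Theorem.
\end{proof}

\begin{example}
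In the Pencil Theorem, $\hat g$ cannot be replaced by $g$. Let $C\subset\PP^1\times\PP^1$ be a general curve whose projections have degrees $k$ and $n$, so that $g=(k-1)(n-1)$ and $\hat g=k(n-1)$. Let $A$, $A'$ be the corresponding line bundles. Suppose $1\le r<k$ and $s=nr/k$ is an integer, and put $d=rs$. The line bundle $A^{s-1}\otimes(A')^{r-1}$ has degree $k(s-1)+n(r-1)$ and at least $d$ independent sections. By \eqref{N-mu},
\[\mu_d(C)\ \ge\ (k-r)(n-s)=(\sqrt{kn}-\sqrt d)^2 .\]
For fixed $k,r$ and $n\to\infty$, this agrees with the bound of the Pencil Theorem up to $o(g)$.

Some hypothesis on the monodromy is also needed. A hyperelliptic curve has pencils of every even degree, while the series $(d-1)g^1_2$ shows that $\mu_d=g-d+1$ for $d\le g$.
\end{example}

\begin{rem}
Our results do not give the exact value of $\mu_d$, and we have no reason to think that the error term is optimal. For $d=2$ the lower bound $\lambda_{g,2}=g-\sqrt g$ is the true slope of a very general curve of genus at least $10$, as recalled in the Introduction. We do not know whether $\mu_d(C)=\lambda_{g,d}$ for fixed $d\ge3$ and $C$ very general of large genus. This would be an analogue for symmetric products of the Nagata-type conjectures of \cite{dhst}.
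\end{rem}

\end{document}
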